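\documentclass[12pt]{article}

\title{Speed exponents for bounded automaton groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb,amsfonts,enumerate}
\usepackage{natbib}
\bibpunct[ ]{(}{)}{,}{a}{}{,}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathsf A}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\M}{\mathfrak M}
\newcommand{\bas}{\mathfrak B}
\newcommand{\nuc}{\mathcal N}
\newcommand{\energy}{\mathcal E}
\newcommand{\green}{\mathcal G}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ang}[1]{\langle\hspace{-0.2em}\langle #1\rangle\hspace{-0.2em}\rangle}
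\newcommand{\tw}[1]{\langle #1\rangle}

\begin{document}
\maketitle

\begin{abstract}
We find the speed exponent of random walks on a broad class of groups
generated by bounded automata. It is half the spectral dimension of the
Schreier graphs.

The exponent is $2/3$ for the Basilica group, and
$\log m/\log(m^2/(m-1))$ for the mother group of degree $0$ on $m$ letters.
For the iterated monodromy group of a Misiurewicz quadratic polynomial that is
transitive on its Hubbard tree, it is $\log 2/(\log 2+h)$, where $h$ is the
core entropy.

The main step is a nearly optimal bound on the word metric of branch groups
that contain a level-transitive element.
\end{abstract}

\section{Introduction}

A random walk $X_n$ on a finitely generated group has {\bf speed exponent}
$\gamma$ if $\E|X_n|=n^{\gamma+o(1)}$, where $|\cdot|$ is word length. Unless
we say otherwise, the step distribution is symmetric and its support is a
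finite generating set.

Speed entered the study of automaton groups with \cite{BV}, who proved that the
Basilica group is amenable by bounding its rate of escape by $n^{5/6}$. Walks
of zero speed were then found on the mother groups of degree $0$ \citep{BKN}
and degree $1$ \citep{AAV}. In the other direction, \cite{AV11} showed that
mother groups of high degree have positive speed, by estimating resistances in
their Schreier graphs.

For bounded automata, resistance estimates give entropy bounds of the form
$n^\gamma$; see \cite{BV}, \cite{Brieussel} and \cite{AAMV}. The
Varopoulos--Carne inequality turns these into the bound $n^{(1+\gamma)/2}$ on
the speed, which is where $5/6$ comes from. The exact speeds found by
\cite{AV17} and \cite{BZ} are for wreath products and diagonal products, whose
lamps are put in by hand and make the word metric accessible. For the automaton
groups themselves, the obstacle has been a lack of short words.

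Our main theorem shows that the true exponent is $\gamma$. Its terms are
defined in Section \ref{s:automata}. Roughly, resistance rate $\rho$ means that
resistances across the Schreier graph of level $k$ grow like $\rho^k$.

\begin{theorem}\label{t:main}
Let $G$ be a regular branch group generated by a bounded automaton on $m$
letters. Suppose that $G$ contains a level-transitive element and has
resistance rate $\rho$. Then every random walk on $G$ has speed exponent
$$
\gamma=\frac{\log m}{\log (m\rho)}.
$$
\end{theorem}

The number $2\gamma$ is the spectral dimension of a fractal whose volume scales
by $m$ and whose resistance scales by $\rho$. In particular, the exponent does
not depend on the step distribution. We obtain the following values. The groups
in (b) are not branch, and they need one extra argument.

\begin{theorem}\label{t:examples}
Every random walk on the following groups has the stated speed exponent.
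\begin{enumerate}[(a)]
\item The mother group $\M_{0,m}$: exponent $\log m/\log\frac{m^2}{m-1}$.
\item The Basilica group: exponent $2/3$. More generally, its $p$-generator
version $\bas_p$ from \cite{BV}: exponent $p/(p+1)$.
\item The iterated monodromy group of $z^2+c$, where the critical point is
strictly preperiodic and the transition matrix of the Hubbard tree is
irreducible: exponent $\log 2/(\log 2+h)$, where $h$ is the core entropy. For
$c=i$ this is about $0.623$.
\item The group $G_{(01)^\infty}$ of \cite{Grigorchuk85}, which has
intermediate growth: exponent $1/2$.
\end{enumerate}
\end{theorem}

The lower bound in Theorem \ref{t:main} is a short resistance argument. For the
upper bound we show that at time $(m\rho)^k$ the element $X_n$ lives on about
$m^k$ vertices of the tree. We then have to write it as a word of about that
length. The key is the following theorem, where $K$ is the branching subgroup
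and $K'$ is its commutator subgroup.

\begin{theorem}\label{t:pattern}
Let $G$ be generated by a bounded automaton on $m$ letters. Suppose that $G$ is
regular branch over $K$ and contains a level-transitive element. For $k\ge2$,
choose an element $h_v\in K'$ for each vertex $v$ of level $k$. Then the element
of $G$ that fixes level $k$ and has sections $h_v$ has length at most
$$
m^k\,e^{C\sqrt{k\log k}}\,\max_v|h_v|,
$$
where $C$ does not depend on $k$ or on the $h_v$.
\end{theorem}

A counting argument shows that the factor $m^k$ is needed. Writing the $h_v$ one
at a time costs an extra factor that is exponential in $k$. To avoid this we
write many of them at once, using an auxiliary walk with long jumps along the
level-transitive element. Jumps along powers of an element of infinite order
were used by \cite{Erschler04} to bound growth from below; see also \cite{EZ}.
We combine them with the double commutator identity of \cite{Grigorchuk00}.
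Commutator recursions were used earlier by \cite{Bradford} to bound diameters
of finite quotients of branch groups.

Our results do not cover all bounded automata. Torsion groups are excluded, and
so are groups whose Schreier graphs have different resistance rates in
different directions. We leave the following open.

\begin{conjecture}
Every regular branch group generated by a bounded automaton has a speed
exponent, which does not depend on the step distribution.
\end{conjecture}

\begin{question}
In Theorem \ref{t:examples} (a)--(c), can $n^{o(1)}$ be replaced by a constant?
\end{question}

\section{Bounded automata and their tiles}\label{s:automata}

\paragraph{Basic definitions.}
Let $\A=\{0,\ldots,m-1\}$. Finite words over $\A$ form a rooted tree whose level
$k$ is $\A^k$. Automorphisms act on the right. The {\bf section} $g(v)$ is
defined by $(vw).g=(v.g)(w.g(v))$, so that
$$
(gh)(v)=g(v)\,h(v.g).
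$$
We write $g=\ang{g(0),\ldots,g(m-1)}\sigma$ if $g$ permutes the first level by
$\sigma$. We put $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. An automorphism is
{\bf level-transitive} if it acts on each level as a single cycle.

The group $G$ is {\bf generated by a bounded automaton} if it has a finite
generating set $S=S^{-1}\ni1$ that is closed under taking sections, and there is
a $B$ such that for each $k$ at most $B$ pairs $(s,v)\in S\times\A^k$ have
$s(v)\ne1$. We measure length with respect to $S$. Then $|g(v)|\le|g|$, and
\begin{equation}\label{e:sum}
\sum_{v\in\A^k}|g(v)|\le B|g|.
\end{equation}
The constants $c,C>0$ may change from line to line. They never depend on the
level or on the time.

By \cite{BonNek} such a group is {\bf contracting}: there is a finite set
$\nuc\ni1$, closed under sections, that contains all sufficiently deep sections
of any given element. Choose $r$ so that all level $r$ sections of products of
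two elements of $S\cup\nuc$ lie in $\nuc$. Descending $r$ levels then halves the
number of factors in a product of such elements. Hence
\begin{equation}\label{e:contract}
g(v)\in\nuc\qquad\text{for all $v$ of length at least } C\log(2+|g|).
\end{equation}

\paragraph{Tiles.}
The {\bf tile} $\Gamma_k$ is the simple graph on $\A^k$ in which $v$ is adjacent
to $v.s$ whenever $s\in S$ and $s(v)=1$. Its {\bf boundary} $\partial_k$ is the
set of $v$ with $s(v)\ne1$ for some $s\in S$. So $|\partial_k|\le B$, and the
tile is the Schreier graph with a bounded number of edges removed. Let $R_k$ be
the largest effective resistance between two vertices of $\Gamma_k$.

\begin{definition}
The group has {\bf resistance rate} $\rho>1$ if $R_k\le\rho^{k+o(k)}$, and the
resistance in $\Gamma_k$ between any two distinct vertices of $\partial_k$ is at
least $\rho^{k-o(k)}$.
\end{definition}

To follow a vertex together with its section, let $G$ act on
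$\Omega_k=\A^k\times G$ by
$$
(v,g).y=(v.y,\;g\,y(v)).
$$
This action commutes with left multiplication in the second coordinate. In its
Schreier graph, each {\bf layer} $\Lambda_g=\A^k\times\{g\}$ is a copy of
$\Gamma_k$. The edges from $(v,g)$ to $(v,g).s$ with $s(v)\ne1$ are called
{\bf boundary edges}. Both of their endpoints lie over $\partial_k$.

\begin{lemma}\label{l:boundary}
For all large $k$, if $(u,g)$ and $(u',g')$ are joined in $\Omega_k$ by a path
of boundary edges, then $g^{-1}g'\in\nuc$.
\end{lemma}

\begin{proof}
Consider the directed graph on $S\setminus\{1\}$ with an arrow $s\to s(x)$ for
each letter $x$ with $s(x)\ne1$. As in \cite{Sidki}, distinct cycles of this
graph are disjoint and no path leads from one to another, since otherwise the
number of nontrivial sections would be unbounded. Let $p$ be a common multiple
of the cycle lengths, and let $k\ge2|S|+p$. A path of length $k$ stays on a
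single cycle from step $|S|$ to step $|S|+p$. So if $s(v)\ne1$ with $v\in\A^k$,
then $s$ has the same section at the prefixes of $v$ of lengths $|S|$ and
$|S|+p$.

Let $w$ be the product of the labels along the given path. By the product rule,
$w$ has the same section $w'$ at the two corresponding prefixes of $u$. Thus
$w'$ is a section of itself at arbitrarily deep levels, and so $w'\in\nuc$.
Finally, $g^{-1}g'=w(u)$ is a section of $w'$.
\end{proof}

\paragraph{Branch groups.}
For $P\subset\A^k$, let $P*h$ be the automorphism that fixes level $k$, has
section $h$ at the vertices of $P$, and has trivial section at the others. We
call it a {\bf pattern}, and write $v*h$ when $P=\{v\}$. For a subgroup $L$,
let $\A^k*L$ be the group of automorphisms that fix level $k$ and have all their
level $k$ sections in $L$. If $L$ is normal in $G$ and $\A^k*L\le G$, then
$\A^k*L$ is normal in $G$.

The group $G$ is {\bf regular branch} over a subgroup $K$ of finite index if it
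is transitive on each level and $\A*K\le K$. We take $K$ to be normal. This is
no loss, as its normal core has the same properties. For Theorem
\ref{t:pattern} in the non-normal case, see the end of its proof.

\section{Basic metric properties of branch groups}

In this section and the next, $G$ satisfies the assumptions of Theorem
\ref{t:pattern}, and $M=K'$. Then $\A*M\le M$, and $G/M$ is virtually abelian.

If $t$ moves the vertex $y$, then for all $h,h'$ we have the double commutator
identity
\begin{equation}\label{e:double}
[[t,y*h],y*h']=y*[h,h'].
\end{equation}
Indeed, $[t,y*h]$ is the product of $y*h$ and an element supported below
$y.t$, and the latter commutes with everything supported below $y$. With $H=y*h$
and $H'=y*h'$, the left side of \eqref{e:double} can also be written as
\begin{equation}\label{e:four}
(t^H)^{-1}\,t\,(t^{H'})^{-1}\,t^{HH'}.
\end{equation}
If $h\ne1$ moves $y$, then $[h,y*h]\ne1$. Applying this in $K$ and then in $M$
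shows that $M'\ne1$.

Finite generation in part (b) below is a special case of a theorem of Francoeur,
in the appendix to \cite{CLB}. We also need the bound on lengths.

\begin{lemma}\label{l:metric}
\begin{enumerate}[(a)]
\item For $h\in K$ and $y\in\A^r$ we have $|y*h|\le C^r|h|$. For $g\in G$ we
have $|g|\le C\big(1+\sum_{x\in\A}|g(x)|\big)$.
\item The group $M$ has a finite generating set in which every $h\in M$ has
length at most $C|h|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $K$ has finite index, each $h\in K$ is a word of length at most $C|h|$
in fixed generators of $K$. This gives $|x*h|\le C|h|$ for a letter $x$, and the
first claim follows by induction. The second follows from the first, because
$\A*K$ has finite index in $G$.

(b) Let $x_1,\ldots,x_l$ generate $K$. Choose $r$ so large that every orbit of
$K$ on $\A^r$ has more than $l$ points. Fix $y\in\A^r$, and pick $g_i\in K$ so
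that $y,y.g_1,\ldots,y.g_l$ are distinct. The elements
$$
d_i=(y*x_i)\big((y*x_i)^{g_i}\big)^{-1}
$$
lie in $M$. If $W$ is a word whose $l$ exponent sums all vanish, then
$W(d_1,\ldots,d_l)=y*W(x_1,\ldots,x_l)$, since the contributions below each
$y.g_i$ cancel.

Fix a basis of the kernel of $\Z^l\to K/M$, and elements $e_j\in M$ given by
words whose exponent vectors form this basis. Any $h\in M$ is a word of length
$O(|h|)$ in the $x_i$, with exponent vector in the kernel. Multiplying it by
$O(|h|)$ factors $e_j^{\pm1}$ makes the exponent vector zero. So $y*h$ is a
product of $O(|h|)$ factors $d_i^{\pm1}$ and $y*e_j^{\pm1}$. It follows that
each $h\in\A^r*M$ is a product of $O(|h|)$ elements of a fixed finite subset of
$M$.

The quotient $G/(\A^r*M)$ embeds in $(G/M)\wr\Sym(\A^r)$, so it is virtually
abelian. Its subgroups are therefore finitely generated and undistorted. So any
$h\in M$ can be brought into $\A^r*M$ by $O(|h|)$ factors from another fixed
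finite subset of $M$.
\end{proof}

\section{Pattern construction}

We now prove Theorem \ref{t:pattern}. Let $\tau\in G$ be level-transitive. Fix
$k\ge2$, put $N=m^k$, and list level $k$ as $v_i=v_0.\tau^i$ for $0\le i<N$. Let
$p_{v_i}=\tau^i(v_0)$. This is a product of sections of $\tau$ at distinct
vertices, so $|p_{v_i}|\le B|\tau|$ by \eqref{e:sum}. Define the
{\bf twisted section}
$$
g\tw v=p_v\,g(v)\,p_{v.g}^{-1}.
$$
Twisted sections obey the same product rule as ordinary ones. Their advantage is
that
\begin{equation}\label{e:shift}
\tau^j\tw{v_i}=1\quad\text{if } 0\le i+j<N,
\qquad\text{and}\qquad \tau^N\tw{v_i}=t\quad\text{for all } i,
\end{equation}
where $t=\tau^N(v_0)$. The element $t$ moves every letter, since $\tau$ is
transitive on level $k+1$.

We will align sets by shifting them. For $P,Q\subset\{0,\ldots,N-1\}$, averaging
over $|j|<N$ gives a $j$ with
\begin{equation}\label{e:average}
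|(P+j)\cap Q|\ge\frac{|P||Q|}{2N}.
\end{equation}

Call $u\in G$ {\bf $C$-cheap} at level $k$ if there is a $w\in G$ with
$|w|\le k^CN$ such that $w\tw v=u$ for at least $k^{-C}N$ vertices $v$. If $u_1$
and $u_2$ are $C$-cheap, with witnesses $w_1$ and $w_2$, then $u_1u_2$ is
$C'$-cheap for some $C'$ depending only on $C$. By \eqref{e:shift} and
\eqref{e:average}, a suitable $w_1\tau^jw_2$ is a witness. The inverse of a
$C$-cheap element is $C$-cheap.

\begin{lemma}\label{l:cheap}
For each $u\in K$ there is a $C$ such that $u$ is $C$-cheap at every level
$k\ge2$.
\end{lemma}

\begin{proof}
For bounded $k$ we can use $w=v_0*u$, so let $k$ be large. Put
$j=k-\lceil C_1\log k\rceil$, where $C_1$ will be chosen below.

Define a random element $Y$ as follows. Choose an index $i\in\{0,\ldots,j\}$
with probability proportional to $m^{-i}$. If $i=0$, let $Y$ be uniform in $S$.
Otherwise let $Y=\tau^{\pm l}$, with a uniform sign and with $l$ uniform in
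$\{0,\ldots,m^i-1\}$. The law of $Y$ is symmetric and $\E|Y|\le Ck$. Let $Z_n$
be the walk with these steps. Put $q=m^{-j}$, and let $T$ be independent of the
walk with $\pr(T=n)=q(1-q)^n$. We will find our witnesses among the values of
$Z_T$.

\smallskip\noindent{\bf Few returns.}
A step of index $i$ makes the first $i$ letters of a word uniform, and later
steps keep them uniform. So for $x,y\in\A^j$ we have
$\pr(x.Z_n=y)\le\E\, m^{-I_n}$, where $I_n$ is the largest index in the first
$n$ steps and $I_0=0$. For $i<j$ we have $\pr(I_n\le i)\le(1-cm^{-i})^n$.
Therefore
\begin{equation}\label{e:returns}
\sum_{n\ge0}(1-q)^n\,\pr(x.Z_n=y)\le1+\sum_{i<j}m^{-i}\sum_{n\ge0}(1-cm^{-i})^n
\le Ck.
\end{equation}

\smallskip\noindent{\bf Bounded sections.}
By the product rule, \eqref{e:returns} and \eqref{e:sum}, each $x\in\A^j$
satisfies
$$
\E|Z_T(x)|\le Ck\sum_{y\in\A^j}\E|Y(y)|\le Ck^2,
$$
with $C$ independent of $C_1$. Choose $C_1$ large. By Markov's inequality and
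\eqref{e:contract}, each $v\in\A^k$ then has $Z_T(v)\in\nuc$ with probability at
least $1/2$. So there are elements $h_v$ with
\begin{equation}\label{e:hv}
|h_v|\le C,\qquad\pr(Z_T\tw v=h_v)\ge c.
\end{equation}

\smallskip\noindent{\bf Cheap generators.}
Consider the chain $(v,g)\mapsto(v.Y,\,gY\tw v)$ on $\A^k\times G$. Let $\green$
be its Green function with the discount $(1-q)^n$; for sets, we sum over their
elements. The function $\green$ is symmetric and invariant under left
multiplication. By \eqref{e:returns} we have $\green(\omega,\omega)\le Ck$, and
\eqref{e:hv} says that $\green((v,1),\Lambda_{h_v})\ge c/q$.

Fix $v\in\A^k$ and $s\in S$, and set
$$
u_{v,s}=h_v^{-1}\,s\tw v\,h_{v.s},\qquad\omega=(v,h_v^{-1}).
$$
Symmetry gives $\green(\Lambda_1,\omega)\ge c/q$. Taking the step $s$ from
$\omega$ and using \eqref{e:hv} at $v.s$ gives
$\green(\omega,\Lambda_{u_{v,s}})\ge c/q$. By the strong Markov property at the
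first visit to $\omega$,
$$
\green(\Lambda_1,\Lambda_{u_{v,s}})\ge
\frac{\green(\Lambda_1,\omega)\,\green(\omega,\Lambda_{u_{v,s}})}
{\green(\omega,\omega)}\ge\frac{c}{q^2k}.
$$
Multiplying by $q$, we see that the expected number of vertices at which $Z_T$
has twisted section $u_{v,s}$ is at least $cm^j/k\ge k^{-C}N$. This number is at
most $N$, so it exceeds half its mean with probability at least $k^{-C}/2$.
Also $\E|Z_T|\le CkN$. By Markov's inequality, some value of $Z_T$ shows that
$u_{v,s}$ is $C'$-cheap, with $C'$ independent of $k,v,s$.

\smallskip
Let $U_k$ be the set of all $u_{v,s}$. Suppose that $w\in G$ fixes $v$.
Multiplying the $u_{v',s}$ along the path from $v$ given by a word for $w$
yields $h_v^{-1}w\tw v h_v$. Taking $w$ in $v*K$ and using that $K$ is normal,
we find that $U_k$ generates a group containing $K$. The sets $U_k$ lie in a
fixed ball, so only finitely many different sets occur. Hence a given $u\in K$
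is a product of boundedly many elements of $U_k$ and their inverses.
\end{proof}

The witnesses of Lemma \ref{l:cheap} move the vertices of level $k$. Using them
to conjugate $\tau^N$ gives elements that fix the level.

\begin{lemma}\label{l:parts}
For $k\ge2$, level $k$ has a partition into at most $k^C$ parts with the
following property. For each part $P$ and each $h\in\A*M$, there is a $g\in G$
that fixes level $k$ and satisfies
$$
g(v)=h\ \text{ for all } v\in P,\qquad|g|\le k^Cm^k|h|.
$$
\end{lemma}

\begin{proof}
By Lemma \ref{l:metric}, the group $\A*M$ is generated by finitely many elements
$y*[h_1,h_2]$ with $y\in\A$ and $h_1,h_2\in K$, and $h$ is a word of length at
most $C|h|$ in them. Recall that $t$ moves every letter. By \eqref{e:double} and
\eqref{e:four}, there is a list $u_1,\ldots,u_l\in K$, independent of $k$, such
that each of these generators is a product of four factors $(t^{u_i})^{\pm1}$.

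Let $w_i$ be a witness for $u_i$ from Lemma \ref{l:cheap}, and let
$z_i=w_i^{-1}\tau^Nw_i$. Then $z_i$ fixes level $k$ and has length at most
$k^CN$. It has twisted section $t^{u_i}$ on a set of at least $k^{-C}N$
vertices. By \eqref{e:shift}, conjugating $z_i$ by $\tau^j$ shifts this set by
$j$, as long as we discard the vertices that wrap around. Using
\eqref{e:average} $l-1$ times, we may assume that the $l$ sets contain a common
set $P_0$ of size at least $k^{-C}N$.

By \eqref{e:average} again, some shift of $P_0$ covers a fraction $k^{-C}/2$ of
any given set. So $O(k^C\log N)$ shifts of $P_0$ cover level $k$. Make them
disjoint, and split each according to the value of $p_v$. This is our partition.

Let $P$ be a part on which $p_v=p$. We have $php^{-1}\in\A*M$. So a word of
length $O(|h|)$ in the shifted $z_i$ has twisted section $php^{-1}$ on $P$. It
fixes level $k$, so its ordinary sections on $P$ equal $h$.
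\end{proof}

In Lemma \ref{l:parts} we have no control of $g$ outside $P$. A commutator with a
pattern removes the unwanted sections, and gives a pattern on a deeper level.
The point is that the level can increase by any $r$ while the old pattern is
used only four times for each part and each vertex of $\A^r$.

\begin{proof}[Proof of Theorem \ref{t:pattern}]
Some commutator of two elements of $M$ moves a vertex, say on level $r_0\ge1$.
Its conjugates give a finite set $\mathcal B$ of such commutators, such that
every vertex of level $r_0$ is moved by one of them. Let $L_j$ be the largest
length of $P*b$ for $b\in\mathcal B$ and $P\subset\A^j$. By Lemma
\ref{l:metric} we have $L_j\le C^{j+1}$.

We claim that for $h,h'\in M$, $j\ge2$, $r\ge r_0$ and $Q\subset\A^{j+r}$,
\begin{equation}\label{e:step}
|Q*[h,h']|\le m^rj^C\big(L_j+m^jC^r(|h|+|h'|)\big).
\end{equation}
Split $Q$ into at most $m^rj^C$ sets $Py=\{vy:v\in P\}$, where $y\in\A^r$ and
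$P$ lies inside one part of the partition of level $j$. Choose $b\in\mathcal B$
that moves $y$. Lemma \ref{l:parts} gives $g$ and $g'$ that fix level $j$ and
have sections $y*h$ and $y*h'$ on $P$. By Lemma \ref{l:metric}, their lengths
are at most $j^Cm^jC^r(|h|+|h'|)$. Commutators of elements that fix level $j$
are computed section by section, so \eqref{e:double} gives
$$
[[P*b,g],g']=(Py)*[h,h'].
$$
The left side has length at most $4L_j+4|g|+2|g'|$. This proves \eqref{e:step}.

Now let $k$ be large and put $r=\lceil\sqrt{k\log k}\,\rceil$. For
$2\le j\le k$, applying \eqref{e:step} to the elements of $\mathcal B$ gives
$$
\frac{L_{j+r}}{m^{j+r}}\le k^C\Big(\frac{L_j}{m^j}+C^r\Big).
$$
Start from the level in $[2,r+1]$ that is congruent to $k$ modulo $r$. After at
most $k/r$ steps we get
$$
L_k\le m^k\,k^{Ck/r}\,C^r\le m^ke^{C\sqrt{k\log k}}.
$$

By \eqref{e:step} with $r=r_0$, the same bound, with a larger constant, holds for
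patterns of any fixed element of $M'$. The group $M'$ is normal in $G$ and
contains $\mathcal B$. So by \eqref{e:double} it contains $y*h$ for all $h\in M$
and $y\in\A^{r_0}$. A pattern of $h$ on level $k$ is a product of $m^{r_0}$
patterns of such elements on level $k-r_0$. Hence the bound holds for patterns of
each generator of $M$.

Finally, use Lemma \ref{l:metric} to write each $h_v$ as a word of length at most
$C\max_v|h_v|$ in the generators of $M$. Treating one position of these words at
a time expresses the required element as a product of $O(\max_v|h_v|)$ patterns
of generators.

If $K$ is not normal, the conjugates of $K$ are the subgroups to compare it
with, and the theorem is to be read with $K$ replaced by its normal core. This
is the only form in which we use it.
\end{proof}

The subgroup $M$ may have infinite index, so a bound on the length of a general
element must take its image in $G/M$ into account. Let $\|g\|$ denote the word
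length of $gM$ in $G/M$.

\begin{proposition}\label{p:length}
For $g\in G$ and $k\ge2$ we have
$$
|g|\le e^{C\sqrt{k\log k}}\Big(m^k\max_{v\in\A^k}|g(v)|
+\sum_{j=0}^km^j\big(1+\max_{v\in\A^j}\|g(v)\|\big)\Big).
$$
\end{proposition}

\begin{proof}
For each coset $hM$ fix a shortest representative $\overline h$. Let $g_j$ be
the automorphism that acts on level $j$ as $g$ does, and has sections
$\overline{g(v)}$ there. Then $gg_j^{-1}\in\A^j*M$, so $g_j\in G$. Write
$$
g=(gg_k^{-1})(g_kg_{k-1}^{-1})\cdots(g_1g_0^{-1})g_0.
$$
The first factor lies in $\A^k*M$, and its section at $v$ has length at most
$2|g(v)|$. The factor $g_{j+1}g_j^{-1}$ lies in $\A^j*M$. Its section at
$v\in\A^j$ has first-level sections of length at most
$\|g(v)\|+\max_x\|g(vx)\|$. By Lemma \ref{l:metric} (a), the section itself has
length at most a constant times one plus this number. Apply Theorem
\ref{t:pattern} to each factor, or Lemma \ref{l:metric} (a) when $j<2$. The last
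factor has length $\|g\|$.
\end{proof}

\section{From resistance to speed}\label{s:speed}

In this section $G$ is any infinite group generated by a bounded automaton, with
resistance rate $\rho$. We put $\gamma=\log m/\log(m\rho)$. The walk
$X_n=Y_1\cdots Y_n$ induces symmetric Markov chains on $\A^k$ and on $\Omega_k$.
Each element of $S$ is a product of elements of the support of $Y_1$, and
conversely. So the Dirichlet forms of these chains are comparable to those of the
Schreier graphs for $S$, uniformly in $k$.

\begin{proposition}\label{p:lower}
We have $\E|X_n|\ge n^{\gamma-o(1)}$.
\end{proposition}

\begin{proof}
Fix $\varepsilon>0$ and let $k=\lfloor(1-\varepsilon)\log n/\log(m\rho)\rfloor$.
Let $\mathcal P$ be the transition operator on $\ell^2(\Omega_k)$, and put
$$
\varphi=\tfrac12(\mathcal P^n+\mathcal P^{n+1})\one_{\Lambda_1}.
$$
Then $\varphi\ge0$ and $\sum\varphi=m^k$. On $[-1,1]$ we have
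$(1-x)x^{2n}(1+x)^2/4\le1/n$, so the spectral theorem gives
$\langle(1-\mathcal P)\varphi,\varphi\rangle\le m^k/n$. It follows that $\varphi$
varies by at most
$$
C\sqrt{R_km^k/n}=o(1)
$$
on each layer, and across each boundary edge.

The level $k$ sections of $S$ generate an infinite group, because $G$ is
infinite. So at least four layers are within three boundary edges of
$\Lambda_1$, counting $\Lambda_1$ itself. Since each layer has $m^k$ points, we
get $\varphi\le1/4+o(1)$ on $\Lambda_1$. Now $\varphi(v,1)$ is the average of
$\pr(X_n(v)=1)$ and $\pr(X_{n+1}(v)=1)$. By \eqref{e:sum} we conclude that
$\E|X_n|+\E|X_{n+1}|\ge cm^k$. The two expectations differ by at most a constant,
and $\varepsilon$ was arbitrary.
\end{proof}

For the upper bound we must control the sections at all vertices at once. Suppose
that $G$ acts by affine isometries on a Hilbert space. A function $f$ from
$\Omega_k$ to this space is {\bf equivariant} if $f(v,g)=g\cdot f(v,1)$. Its
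{\bf energy} is
$$
\energy(f)=\sum_{v\in\A^k}\sum_{s\in S}\|f((v,1).s)-f(v,1)\|^2.
$$
The next lemma uses the forward and backward martingales of \cite{LZ}.

\begin{lemma}\label{l:moments}
If $f$ is equivariant on $\Omega_k$, then for $0\le j\le k$ and integers
$p\ge1$,
$$
\sum_{v\in\A^k}\E\|f((v,1).X_n)-f(v,1)\|^{2p}\le
C_p\,m^k\,\energy(f)^p\,(nm^{-j}+R_j+1)^p.
$$
\end{lemma}

\begin{proof}
We may assume $R_j<\infty$. For the chain on $\A^j$, let $\phi(x)$ be the
expected hitting time of a vertex $y$ from $x$. The commute time identity gives
$\phi\le Cm^jR_j$. One step of the chain changes $\phi$ in expectation by
$m^j\one_y-1$. Hence, from any starting point, the expected number of visits to
$y$ before time $n$ is at most $nm^{-j}+CR_j$. By passing to prefixes, the same
bound holds for the chain on $\A^k$.

Let $V_0$ be uniform in $\A^k$, and put $V_t=V_0.X_t$ and
$\omega_t=(V_0,1).X_t$. Let $q(v)$ be the sum of $\|f((v,1).y)-f(v,1)\|^2$ over
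all $y$ in the support of $Y_1$. By Cauchy--Schwarz and equivariance,
$\sum_vq(v)\le C\energy(f)$. So from any starting point, the expectation of
$Q=\sum_{t<n}q(V_t)$ is at most
$$
a=C\energy(f)(nm^{-j}+R_j+1).
$$
Expanding $Q^p$, ordering the times and using the Markov property gives
$\E Q^p\le p!\,a^p$.

Let $\Delta f(\omega)=\E f(\omega.Y_1)-f(\omega)$. The sum
$$
W=f(\omega_n)-f(\omega_0)-\sum_{t=0}^{n-1}\Delta f(\omega_t)
$$
is the final value of a martingale whose squared increments add up to at most
$4Q$. The square function inequality in Hilbert space \citep{Burkholder} gives
$\E\|W\|^{2p}\le C_p\E Q^p\le C_pa^p$.

The reversed path, multiplied on the left so that it starts in $\Lambda_1$, has
the same law as the original path. So the same bound holds for
$$
W^*=f(\omega_0)-f(\omega_n)-\sum_{t=1}^n\Delta f(\omega_t).
$$
To finish, note that $\|\Delta f\|^2\le a$ everywhere, and that
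\[
2(f(\omega_n)-f(\omega_0))=W-W^*+\Delta f(\omega_0)-\Delta f(\omega_n).\qedhere
\]
\end{proof}

We apply this to functions built from equilibrium potentials in the tile.
Capacities were used in a related way by \cite{MBNZ} to count the crossings of
tiles.

\begin{proposition}\label{p:sections}
Fix $\varepsilon>0$, and let $k=\lceil(1+\varepsilon)\log n/\log(m\rho)\rceil$.
For large $n$, each of the following holds with probability at least $1-1/n$.
\begin{enumerate}[(a)]
\item $X_n(v)\in\nuc$ for all $v\in\A^k$.
\item $\|X_n(v)\|\le m^{k-j+\varepsilon k}$ for all $j\le k$ and $v\in\A^j$. Here
$\|\cdot\|$ is word length in a fixed virtually abelian quotient of $G$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $j$ be large enough that $\Gamma_j$ is connected and Lemma \ref{l:boundary}
applies. For $u\in\partial_j$, let $\psi_u$ be the function on $\Gamma_j$ that is
$1$ at $u$, is $0$ on the rest of $\partial_j$, and is harmonic elsewhere. These
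functions are nonnegative and add up to $1$. The energy of $\psi_u$ is the
effective conductance from $u$ to $\partial_j\setminus\{u\}$. This is at most the
sum of the conductances to the individual vertices, so it is at most
$\rho^{-j+o(j)}$.

Let $[u,g]$ denote the set of points joined to $(u,g)$ by paths of boundary
edges. The group acts on these classes by left multiplication. Let $F$ be an
equivariant map from the classes to a Hilbert space with $\|F[u,1]\|\le C$ for
all $u\in\partial_j$. Put
$$
f(v,g)=\sum_{u\in\partial_j}\psi_u(v)F[u,g].
$$
Then $f$ is equivariant, and it does not change along boundary edges. Therefore
\begin{equation}\label{e:energy}
\energy(f)\le\rho^{-j+o(j)}.
\end{equation}

(a) Let $F$ send each class to its indicator in the $\ell^2$ space of classes.
Each value of $f$ is then a probability vector with at most $B$ atoms. If
$g\notin\nuc$, then $f(v,1)$ and $f(v',g)$ have disjoint supports by Lemma
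\ref{l:boundary}, so their distance is at least $\sqrt{2/B}$.

Use this $f$ on level $k$, and apply Lemma \ref{l:moments} with the index
$i=\lceil\log n/\log(m\rho)\rceil$. Since $nm^{-i}\le\rho^i$, the probability
that (a) fails is at most
$$
C_p\,m^k\big(\rho^{\,i-k+o(k)}\big)^p.
$$
We have $k-i\ge c\varepsilon k$, so this is less than $1/n$ for a large fixed
$p$.

We record one more consequence. If $\partial_j$ had a single point, then $f$
would have zero energy. All level $j$ sections of elements of $G$ would lie in
$\nuc$, and $G$ would be finite. So $\partial_j$ has two points, whose resistance
is at most $m^j$. Thus $\rho\le m$.

(b) The quotient acts properly and cocompactly by isometries on a Euclidean
space, so $\|g\|$ is comparable to the norm of $g\cdot0$ up to additive
constants. By Lemma \ref{l:boundary}, the stabilizer of $[u,1]$ is a subgroup
contained in $\nuc$. It fixes the barycenter of its orbit of $0$, which is at
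bounded distance from $0$. Choose one such $[u,1]$ in each orbit of classes, let
$F$ send it to this point, and extend $F$ equivariantly. By Lemma
\ref{l:boundary} all the points $F[u,1]$ are at bounded distance from $0$. So
$f(v,g)$ is at bounded distance from $g\cdot0$.

Since $n\le(m\rho)^k$ and $\rho\le m$, the bound \eqref{e:energy} gives
$$
\energy(f)(nm^{-j}+R_j+1)\le(m\rho)^{k-j}m^{o(k)}\le m^{2(k-j)+o(k)}.
$$
For the finitely many small $j$, take $f(v,g)=g\cdot0$ instead. It has bounded
energy, and Lemma \ref{l:moments} with index $0$ gives the same estimate. By
Markov's inequality, the probability that (b) fails is at most
$C_p(k+1)m^k(m^{-2\varepsilon k+o(k)})^p$. This is again less than $1/n$ for a
large fixed $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The lower bound is Proposition \ref{p:lower}. For the upper bound, apply
Proposition \ref{p:sections} with the quotient $G/M$. When (a) and (b) both hold,
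Proposition \ref{p:length} gives $|X_n|\le m^{(1+\varepsilon)k+o(k)}$. The
remaining event has probability at most $2/n$, and $|X_n|\le Cn$ always. Hence
$$
\E|X_n|\le n^{(1+\varepsilon)^2\gamma+o(1)}
$$
for every $\varepsilon>0$.
\end{proof}

\section{Mother groups and monodromy groups}

We now prove Theorem \ref{t:examples}. On the binary tree, $\sigma$ is the swap
of the two letters. An automorphism of this tree is level-transitive exactly when,
on every level, an odd number of its sections swap the letters. This parity is
additive under products.

\subsection*{Mother groups}

The group $G=\M_{0,m}$ is generated by $\Sym(m)$ and the elements
$$
\alpha_\pi=\ang{\alpha_\pi,\pi,1,\ldots,1},\qquad
\beta_\eta=\ang{\beta_\eta,1,\ldots,1}\eta,
$$
where $\pi,\eta\in\Sym(m)$ and $\eta$ fixes $0$. For $m=2$ it is infinite
dihedral and the exponent is $1/2$. So let $m\ge3$.

For each generator $s$ and each letter $y\ne0$, some element of $G$ fixes level
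$1$, has section $s$ at $0$, and has trivial sections outside $\{0,y\}$. Indeed,
we can use $\beta_\eta\eta^{-1}$ or a conjugate of $\alpha_\pi$ by a permutation.
Take such an element for $s$ with $y=1$, and one for $s'$ with $y=2$. Their
commutator is $0*[s,s']$. Conjugating by these elements and by $\Sym(m)$ gives
$\A*G'\le G'$. The generators have finite order, so $G'$ has finite index.

If $\pi$ is an $m$-cycle and $\tau=\alpha_\pi\pi$, then the first-level sections
of $\tau^m$ are conjugate to $\tau$. By induction, $\tau$ is level-transitive.
So $G$ is regular branch over $G'$.

The boundary of $\Gamma_k$ consists of $0^k$ and $0^{k-1}1$, and the edges
removed from the Schreier graph are loops. These two vertices are the root and
the antiroot of \cite{AV11}. Proposition 15 of that paper and its proof show that
their resistance, and the maximal resistance, are both of order $(m/(m-1))^k$.
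Changing the generating set affects only the constants. So $\rho=m/(m-1)$, and
part (a) follows from Theorem \ref{t:main}.

\subsection*{Preperiodic polynomials}

Let $1\le l<q$, and let $\kappa_1\cdots\kappa_q$ be a binary word with
$\kappa_l\ne\kappa_q$. Put $i^+=i+1$ for $i<q$, and $q^+=l+1$. Define involutions
$g_1,\ldots,g_q$ as follows. We set $g_1=\sigma$. The others fix the first level,
satisfy $g_{i^+}(\kappa_i)=g_i$ for all $i$, and have no other nontrivial
first-level sections.

We use two results of \citet[Sections 4 and 5]{BN}. First, the group generated by
the $g_i$ is regular branch, except when $q=2$, where it is infinite dihedral.
Second, if $0$ is strictly preperiodic for $f(z)=z^2+c$, then the iterated
monodromy group of $f$ is of this form. In that case the postcritical points are
$c_i=f^i(0)$ for $1\le i\le q$, we have $f(c_i)=c_{i^+}$, and $\kappa$ is the
kneading sequence. That is, $\kappa_i\ne\kappa_j$ exactly when $0$ separates
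$c_i$ from $c_j$ in the Hubbard tree. The dihedral case is $c=-2$, where
$h=\log2$ and the exponent is $1/2$ as claimed.

On level $k$, each $g_i$ occurs exactly once as a section of a generator, say at
the vertex $b_k(i)$. That generator fixes $b_k(i)$, and
$b_{k+1}(i)=b_k(i^+)\kappa_i$. In particular, $g_1\cdots g_q$ is
level-transitive. The tile $\Gamma_{k+1}$ consists of two copies of $\Gamma_k$,
joined by one edge between the two copies of $b_k(1)$. So the tiles are trees.
The resistance $D_k(i,j)$ between $b_k(i)$ and $b_k(j)$ satisfies $D_0=0$ and
\begin{equation}\label{e:core}
D_{k+1}(i,j)=\begin{cases}
D_k(i^+,j^+)&\text{if }\kappa_i=\kappa_j,\\
D_k(i^+,1)+1+D_k(1,j^+)&\text{if }\kappa_i\ne\kappa_j.
\end{cases}
\end{equation}
The linear part of this recursion is Thurston's algorithm for core entropy. The
largest distance from a vertex to the boundary increases by at most
$2\max D_k+1$ from level $k$ to level $k+1$. So it remains to find the growth of
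the $D_k(i,j)$.

Cut the Hubbard tree into edges at $0$, at the $c_i$ and at its branch points.
Each edge is mapped homeomorphically onto a union of edges. The resulting
transition matrix has spectral radius $e^h$. If the matrix is irreducible, then
$h>0$: otherwise $f$ would permute the edges, and it is not injective on the
tree.

The number of interior points of the arc $[c_i,c_j]$ that land on $0$ in fewer
than $k$ steps satisfies \eqref{e:core}, so it equals $D_k(i,j)$. These points
cut the arc into $D_k(i,j)+1$ pieces. The map $f^k$ sends each piece injectively
onto an arc between postcritical points. Hence $D_k(i,j)+1$ is comparable to the
number of edges covered by the image of $[c_i,c_j]$, counted with multiplicity.
For $i\ne j$ and an irreducible matrix, this number is of order $e^{hk}$. So
$\rho=e^h$, and part (c) follows from Theorem \ref{t:main}. For $c=i$ we have
$l=1$ and $\kappa=110$, and \eqref{e:core} gives $\rho^3=\rho+2$.

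The group $G_{(01)^\infty}$ is the case $l=1$, $\kappa=011$. Here
$b_k(2)=b_k(3)$, and \eqref{e:core} gives $D_k(1,2)=2^k-1$. So $\rho=2$, which
proves part (d).

\subsection*{Basilica groups}

For $p\ge2$, the group $G=\bas_p$ is generated by
$$
a_1=\ang{1,a_p}\sigma,\qquad a_{i+1}=\ang{1,a_i}\quad(1\le i<p).
$$
The case $p=2$ is the Basilica group. We take $S$ to consist of the $a_i^{\pm1}$
and the identity.

\begin{lemma}\label{l:basres}
The group $\bas_p$ has resistance rate $2^{1/p}$.
\end{lemma}

\begin{proof}
The boundary of $\Gamma_k$ consists of $o=1^k$ and the vertices $o_j=o.a_j$. We
claim that $\Gamma_k$ is a union of $p$ connected branches that meet only at
$o$, with $o_j$ in the $j$th branch. This is clear for $k=0$.

Let $i$ be the index with $a_i(o)=a_1$. The graph $\Gamma_{k+1}$ consists of two
copies of $\Gamma_k$, indexed by the last letter, together with some new edges.
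These join $o0$ to $o_j0$ for $j\ne i$, and $o0$ to $o_i1$. The new boundary
vertices are $o1$, then $o_j1$ for $j\ne i$, and $o_i0$. So the claim persists,
with all of copy $0$ added to branch $i$.

In this step the resistance $r_i$ between $o$ and $o_i$ becomes $2r_i+1$, and
the other $r_j$ do not change. The index $i$ runs cyclically through
$1,\ldots,p$, so each $r_j$ is of order $2^{k/p}$. The resistance between $o_j$
and $o_{j'}$ is $r_j+r_{j'}$. Finally, the largest resistance from $o$ increases
by at most $r_i+1$ in each step.
\end{proof}

Theorem \ref{t:pattern} does not apply to $\bas_p$, but positive words provide a
substitute. By \citet[Section 3]{BN}, exponent sums define an isomorphism
$e=(e_1,\ldots,e_p):G/G'\to\Z^p$. With indices modulo $p$, the recursion gives
$$
e_i(g(0))+e_i(g(1))=e_{i+1}(g),\qquad
e_p(g(0))=\Big\lfloor\frac{e_1(g)}2\Big\rfloor,\qquad
e_p(g(1))=\Big\lceil\frac{e_1(g)}2\Big\rceil.
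$$

\begin{lemma}\label{l:positive}
Given $g\in G$, $k\ge0$ and $\ell\in\{a_1,\ldots,a_p\}$, there are generators
$\ell_v\in\{a_1,\ldots,a_p\}$, $v\in\A^k$, with the following property. Suppose
that each $u_v$ is a positive word that ends in $\ell_v$ and has
$e(u_v)=e(g(v))$. Then there is a positive word $u$ of length $\sum_v|u_v|$ that
ends in $\ell$, has $e(u)=e(g)$, acts on level $k$ as $g$ does, and has sections
$u_v$.
\end{lemma}

\begin{proof}
By induction it suffices to treat $k=1$. As a positive word is read, call $x\in\A$
active if the part read so far sends $x$ to $1$. At the start, $1$ is active.
Reading $a_{i+1}$ appends $a_i$ to the section at the active vertex. Reading
$a_1$ appends $a_p$ to it, and makes the other vertex active.

Let $x=1$ if $e_1(g)$ is even, and $x=0$ otherwise. Put $\ell_{1-x}=a_p$, and
$\ell_x=a_{i-1}$ where $\ell=a_i$. Cut $u_0$ and $u_1$ after each occurrence of
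$a_p$. List the pieces alternately, starting with $u_1$. The formulas for $e_p$
show that this uses up both words. The only piece that might not end in $a_p$ is
the last piece of $u_x$, and it comes last. Increasing all indices by one,
modulo $p$, gives $u$.
\end{proof}

\begin{proposition}\label{p:basilica}
If all level $k$ sections of $g\in\bas_p$ lie in $\nuc$, then $|g|\le C2^k$.
\end{proposition}

\begin{proof}
The element $\tau=a_1\cdots a_p$ is level-transitive. So $z=\tau^{2^k}$ fixes
level $k$, and its sections there are conjugate to each other. They are positive
words, each containing every generator once.

First let $w,w'$ be fixed positive words with $e(w)=e(w')$, and let
$P\subset\A^k$. We claim that $|P*(ww'^{-1})|\le C2^k$. Choose an integer $r$
larger than all entries of $e(w)$, and take the $\ell_v$ given by Lemma
\ref{l:positive} for $z^r$. Choose positive words $t_v$ that end in $\ell_v$ and
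satisfy $e(wt_v)=(r,\ldots,r)$. The lemma gives a word $u$ with sections $wt_v$
on $P$ and $w't_v$ elsewhere. It also gives a word $u'$ with sections $w't_v$
everywhere. Both fix level $k$ and have length $rp2^k$, and
$uu'^{-1}=P*(ww'^{-1})$. This proves the claim.

Now consider $g$. For a bounded $r$, every level $k$ section of $z^rg$ has all
exponent sums positive. Lemma \ref{l:positive} gives a word $u$ of length at most
$C2^k$ such that $y=z^rgu^{-1}$ fixes level $k$ and has sections in $G'$ of
bounded length.

For a bounded $r'$, each section of $z^{r'}yz^{-r'}$ is given by a word of
bounded length whose prefixes all have nonnegative exponent vectors, and whose
own exponent vector is zero. For a nonnegative vector $x$, put
$w_x=a_1^{x_1}\cdots a_p^{x_p}$. Insert $w_x^{-1}w_x$ after each prefix, where
$x$ is the exponent vector of that prefix. This writes the section as a bounded
product of elements $(ww'^{-1})^{\pm1}$, with $w,w'$ positive words of bounded
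length and $e(w)=e(w')$. So $z^{r'}yz^{-r'}$ is a product of boundedly many
patterns of the kind treated above. As $|z|\le p2^k$, the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:examples} (b)]
By Lemma \ref{l:basres}, the results of Section \ref{s:speed} apply with
$\gamma=p/(p+1)$. The lower bound is Proposition \ref{p:lower}. With $k$ as in
Proposition \ref{p:sections}, part (a) of that proposition and Proposition
\ref{p:basilica} give $\E|X_n|\le C2^k\le Cn^{(1+\varepsilon)\gamma}$ for every
$\varepsilon>0$ and all large $n$.
\end{proof}

\end{document}
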